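\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{cor}
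\DeclareMathOperator{\ord}{ord}

\title{Symbols of elliptic units and Greenberg's generalized conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K_0$ be a finite abelian extension of an imaginary quadratic field $F$, and let $p$ be any prime. We prove Greenberg's generalized conjecture for the fields $K_0F(p^n)$ with $n$ large, and for all their finite $p$-extensions unramified outside $p$. This includes all but finitely many $p$-power division fields of any CM elliptic curve over $\Q$. Nothing is assumed about class groups or about the splitting of $p$. The main step is that Steinberg symbols of elliptic units generate a subgroup of finite index in the inverse limit of $K_2/p$ up the tower. We obtain this by taking the Kolyvagin derivative of a pushforward relation on the square of a CM elliptic curve, of the kind underlying the Eisenstein cocycles of Sharifi--Venkatesh and Xu.
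\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Evaluating the symbol $\{1-z_1,1-z_2\}$ at torsion points of $\mathbb{G}_m^2$ gives Steinberg symbols of cyclotomic units. Sharifi--Venkatesh \cite{SV} and Xu \cite{Xu} showed that the Hecke relations among these values come from identities on $\mathbb{G}_m^2$ itself. For an elliptic curve $E$ with complex multiplication, the corresponding object is a symbol
\[
\{g_1(z_1),g_2(z_2)\}
\]
of two theta functions on $E^2$, and its values are symbols of elliptic units.

Such identities bound the span of the symbols from above. The arithmetic applications need a bound from below. One of the original motivations of McCallum and Sharifi \cite[\S10]{MS} was the following problem. For a number field $L$, let $\widetilde L$ be the compositum of its $\Z_p$-extensions, and let $X(\widetilde L)$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $\widetilde L$. \emph{Greenberg's generalized conjecture} \cite[Conjecture 3.5]{Gr} says that $X(\widetilde L)$ is pseudo-null: its support over $\Z_p[[\Gal(\widetilde L/L)]]$ has codimension at least two.

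In this article we show that the identities on $E^2$ also give the lower bound. We then deduce Greenberg's conjecture at all large levels of the $p$-power ray class tower over any abelian extension of an imaginary quadratic field.

\subsection{Relation to existing work}

The known cases of the conjecture mostly require a small class group. Minardi \cite{Min} treated imaginary quadratic fields of class number prime to $p$, and Fujii \cite{Fuj} certain CM fields with the same property. McCallum \cite{McC} treated $\Q(\mu_p)$ under hypotheses which include index of irregularity one, and Sharifi \cite{Sh1} used computations of cup products to treat $p<1000$. Further criteria are in \cite{AB,NQD}, and Marshall \cite{Mar} proved a going-up theorem. The idea of deducing pseudo-nullity from cup products is due to \cite{MS}. Our form of it is modelled on the inclusion of tangent cones in resonance varieties in topology \cite{Lib}.

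The generation of $K_2$ by symbols of cyclotomic units is the surjectivity part of Sharifi's conjecture; see the survey \cite{Sh2}. Over imaginary quadratic fields, Lecouturier--Sharifi--Shih--Wang \cite{LSSW} construct Eisenstein maps from Bianchi homology to $K_2[\frac1{30}]$, without addressing their image. We take from \cite{SV,LSSW} the principle that a trace-fixed class is determined by its residues (compare also \cite{BKL}). From \cite{Xu} we take the use of pushforwards by non-unimodular matrices, and the computation of their effect on torsion sections.

Three older ideas also enter. The auxiliary primes and derivative operators are those of Thaine, Rubin and Kolyvagin \cite{Tha,Rub,Kol}. Our removal of auxiliary primes is akin to the generation of homology by modular symbols with prime power denominators, studied by Kim--Sun and Kwon (see \cite{Kw}). Finally, we prove the non-vanishing of elliptic units modulo $p$ by Sinnott's method \cite{Sin}, following its use at split primes in \cite{Gil,Sch,OV}.

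\subsection{Structure of the paper}

Section \ref{s:prelim} fixes notation and states the results we quote. Section \ref{s:symbols} proves the generation theorem, using one lemma whose proof is in Appendix \ref{s:app}. Section \ref{s:greenberg} deduces Greenberg's conjecture, and uses only the statement of the generation theorem.

\subsection{Summary of methods and results}

Throughout, $F$ is an imaginary quadratic field, $F(\fm)$ is its ray class field of modulus $\fm$, $K_0/F$ is a finite abelian extension, and $p$ is any prime. Put $K_\infty=K_0F(p^\infty)$, and let $\Gamma\cong\Z_p^2$ be an open subgroup of $\Gal(K_\infty/F)$. Consider
\[
M=\varprojlim_{L\subset K_\infty}K_2(\cO_L[1/p])/p ,
\]
where $L$ runs over number fields. Two norm-compatible systems of units $\eps,\eps'$ and a layer $L$ give an element $\eps_L\smile\eps'=(\{\eps_L,\eps'_{L'}\})_{L'\supset L}$ of $M$. Let $M^0$ be the closed subgroup generated by these elements, for $\eps,\eps'$ among the systems of elliptic units \eqref{eq:units}.

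\begin{thm}\label{thm:gen}
The module $M$ is torsion over $\F_p[[\Gamma]]$, and $M^0$ has finite index in $M$.
\end{thm}

The first assertion is the vanishing of a two-variable $\mu$-invariant, which for split $p$ follows from \cite{Gil,Sch,OV}. For the second, let $x$ be a functional which kills $M^0$. A relation on $E^2$ shows that $x$ also kills the transfers of symbols with an auxiliary prime $\lambda$ in their level. The Kolyvagin derivative of those symbols is an explicit combination of the ideal classes above $\lambda$. Varying $\lambda$, we find that $x$ kills nearly the whole class group.

\subsubsection{Application to Greenberg's conjecture}

Our main result is the following.

\begin{thm}\label{thm:main}
There is an integer $n_0$ such that $X(\widetilde L)$ is pseudo-null for every finite extension $L$ of $K_0F(p^{n_0})$ inside its maximal pro-$p$ extension unramified outside $p$. In particular, Greenberg's generalized conjecture holds at $p$ for $K_0F(p^n)$ for all $n\geq n_0$.
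\end{thm}

\begin{cor}\label{cor:cm}
Let $\mathsf E/\Q$ be an elliptic curve with complex multiplication, and let $p$ be any prime. Then Greenberg's generalized conjecture holds at $p$ for $\Q(\mathsf E[p^n])$ for all sufficiently large $n$.
\end{cor}

The mechanism is that, along a suitable $\Z_p$-extension inside $K_\infty$, the size of $H^2$ stays bounded, while Theorem \ref{thm:gen} forces the ranks of the relevant cup product pairings to grow. Eventually this leaves no room for a divisor in the support of the Iwasawa module.

\subsection{Future work}

We give no bound for $n_0$, and we do not prove the conjecture for $K_0$ itself. Nor do we prove pseudo-nullity over the smaller tower $K_\infty$, which is the kind of hypothesis used in \cite{BCG}. It would be interesting to know how far down the tower the method can reach.

\section{Preliminaries}\label{s:prelim}

\subsection{$K_2$ and \'etale cohomology}

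Let $L$ be a totally imaginary number field containing $\mu_p$, and put $R_L=\cO_L[1/p]$. The finite group $K_2(R_L)$ is the kernel in $K_2(L)$ of the tame symbols at the primes $\fL\nmid p$. By \cite[Theorem 5.4]{Tat} and \cite{Sou}, the Galois symbol gives
\begin{equation}\label{eq:tate}
K_2(R_L)\otimes\Z_p\hookrightarrow H^2(L,\Z_p(2)),\qquad K_2(R_L)/p\cong H^2(R_L,\mu_p^{\otimes2}).
\end{equation}
It takes symbols to cup products and transfers to corestrictions; we write $\tr$ for both of the latter. By \cite[Theorem 6.2]{Tat} and its proof, there is an exact sequence
\begin{equation}\label{eq:iota}
0\to\Pic(R_L)\otimes\mu_p\xrightarrow{\ \iota\ }K_2(R_L)/p\to\bigoplus_{\fq\mid p}\mu_p ,
\end{equation}
in which $\iota$ is the following connecting map. If $\xi\in K_2(L)$ has tame symbol $\zeta_\fL\bmod\fL$ at each $\fL\nmid p$, with $\zeta_\fL\in\mu_p$, then $\iota(\sum[\fL]\otimes\zeta_\fL)$ is the class of $p\xi$. In particular $\iota$ commutes with transfers.

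\subsection{Theta functions and elliptic units}\label{s:theta}

Let $\cO$ be the ring of integers of $F$, and put $\cO_p=\cO\otimes\Z_p$. A \emph{CM curve} is an elliptic curve over $\overline\Q$ with normalized action of $\cO$. We use the following facts; see \cite[II.1]{dS} and \cite[\S1, \S15]{Kat}.

Suppose $\cO^\times$ injects into $(\cO/\fm)^\times$. Then each CM curve has a model over $F(\fm)$ with rational $\fm$-torsion. These models have good reduction outside $\fm$, and the $\cO$-linear maps between them are defined over $F(\fm)$. For $\fm\mid\fm'$, their $\fm'$-torsion generates $F(\fm')$. The action on it identifies $\Gal(F(\fm')/F(\fm))$ with the kernel of $(\cO/\fm')^\times\to(\cO/\fm)^\times$, independently of the curve.

For an integer $c>1$ prime to $6$, each elliptic curve $E'$ carries a canonical function $\theta_{E'}$ with divisor $c^2(0)-E'[c]$. These functions are compatible with norms along isogenies of degree prime to $c$. The value at a torsion point of a CM curve is a unit if the order of the point is prime to $c$ and has at least two distinct prime factors. If $s$ is a finite id\`ele of $F$ with Artin symbol $\sigma_s$, then
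\begin{equation}\label{eq:rec}
\sigma_s\bigl(\theta_{\C/\cO}(t)\bigr)=\theta_{\C/s^{-1}\cO}(s^{-1}t)\qquad(t\in F/\cO,\ ct\neq0).
\end{equation}

We now make some choices, in this order.
\begin{enumerate}
\item Choose an integer $f$ prime to $p$, with at least two distinct prime factors, such that $K_0\subset F(fp^\infty)$. Take $c$ prime to $6pf$.
\item Let $E=\C/\cO$. For each isomorphism class of CM curves $E'$, choose an $\cO$-linear isogeny $\phi_{E'}\colon E\to E'$ of degree prime to $p$, with $\phi_E=1$. Put $N=cf\prod\deg\phi_{E'}$.
\item Let $\mathsf U\subset\SL_2(\cO[1/p])$ be generated by the upper and lower unipotent matrices congruent to $1$ modulo $N$. Since $\cO[1/p]$ has infinitely many units, $\mathsf U$ has finite index \cite{Vas,Lie}. Every finite index subgroup of $\SL_2(\cO[1/p])$ is a congruence subgroup \cite{Ser}. Choose a multiple $N'$ of $N$, prime to $p$, such that $\mathsf U$ contains the principal congruence subgroup of level $N'$.
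\item Fix a prime $\fp\mid p$ of $F$. Choose a generator $\pi\equiv1\pmod N$ of a power of $\fp$, so high that the power of $p$ given by $q=\pi\bar\pi$ satisfies $p^2\mid q$ and $K_0\subset F(fq)$.
\end{enumerate}

For $n\geq1$ put $K_n=K_0F(q^n)$, and write $K=K_1$. We use the models of CM curves over $F(q)$, so that $K_n=K(E[q^n])$. From now on
\[
\Gamma=\Gal(K_\infty/K)=1+q\cO_p,\qquad\cG=\Gal(K_\infty/F),\qquad G_n=\Gal(K_n/F).
\]
A \emph{layer} is a finite extension $L$ of $K$ in $K_\infty$, and $\Gamma_L=\Gal(K_\infty/L)$.

Let $J=\Gal(F(fq)/K)\subset(\cO/f)^\times$. Let $\cT$ be the finite set of functions on $E$ of the form
\[
g(P)=\prod_{\alpha\in J}\theta_{E'}(\alpha P_0+\phi_{E'}P),\qquad P_0\text{ an $\cO$-generator of }E'[f].
\]
Each $g\in\cT$ is defined over $K$, has divisor supported on $E[N]-\{0\}$, and takes unit values at torsion points of order prime to $N$. Moreover
\begin{equation}\label{eq:norm}
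[\beta]_*g=g\qquad(\beta\in\cO,\ \beta\equiv1\bmod N).
\end{equation}
Fix $g_0\in\cT$ with $E'=E$. By \eqref{eq:rec}, for $\sigma=\sigma_s$ there are $g_\sigma\in\cT$ and $\eta_\sigma\in\cO_p^\times\cap F^\times s_p^{-1}$ such that
\begin{equation}\label{eq:conj}
\sigma(g_0(P))=g_\sigma(\eta_\sigma P)\qquad(P\in E[p^\infty]).
\end{equation}

Let $T$ be the $p$-adic Tate module of $E$ and $V=T[1/p]$, so that $V/T=E[p^\infty]$. Let $V^\times$ be the set of generators of $V$ over $F\otimes\Q_p$. For $v\in V^\times$ and a layer $L$, the orbit $\Gamma_Lv$ is compact and open. For $g\in\cT$ put
\begin{equation}\label{eq:units}
\eps(g,v)_L=\prod_{P\in q^{-r}\Gamma_Lv/T}g(P)\in\cO_L^\times\qquad(r\gg0).
\end{equation}
This is independent of $r$ by \eqref{eq:norm}, and is norm-compatible in $L$. The set $\cC$ of all these systems is stable under $\Gamma$. Fix a generator $v_0$ of $T$, and for $n\geq1$ put
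\[
P_n=q^{-n}v_0\bmod T,\qquad\eps_n=g_0(P_n)=\eps(g_0,v_0)_{K_n}.
\]

\subsection{Iwasawa modules}

Write $\Omega(G)=\F_p[[G]]$ and $\Omega=\Omega(\Gamma)$. Fix a generator $\zeta$ of $\mu_p\subset K$, and use it to trivialize Tate twists modulo $p$ over $K$. Taking limits over layers, put
\[
U=\varprojlim H^1(R_L,\F_p),\qquad M=\varprojlim H^2(R_L,\F_p),\qquad Y=\varprojlim\Pic(R_L)/p .
\]
The $\Omega$-modules $M$ and $Y$ are finitely generated. By class field theory, the decomposition groups in $\Gamma$ of primes above $p$ are open. Hence \eqref{eq:iota} shows that $\iota(Y\otimes\mu_p)$ has finite index in $M$.

For $a\in H^1(R_L,\F_p)$ and $u\in U$, the cup products in the layers above $L$ define $a\smile u\in M$. This is unchanged if $a$ is restricted to a larger layer. The group $M^0$ is the $\Omega$-submodule generated by the $\eps_L\smile\eps'$ with $\eps,\eps'\in\cC$.

\section{Construction and application of the elliptic symbols}\label{s:symbols}

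\subsection{Trace-fixed symbols and pushforwards}

Fix $m\geq1$, and regard $A=E^2$ as a surface over $K_m$. Let $\mathcal N$ be its set of torsion points of order prime to $N$. Using continuous \'etale cohomology \cite{Jan}, consider the residue map
\[
\partial\colon\cH=\varinjlim_ZH^2(A-Z,\Z_p(2))\longrightarrow\mathcal R=\bigoplus_DH^1(K_m(D),\Z_p(1)),
\]
where $Z$ runs over divisors disjoint from $\mathcal N$, and $D$ over irreducible curves. A class $\xi\in\cH$ can be restricted to a finite Galois-stable set $C\subset\mathcal N$ and then corestricted to $K_m$. We call the result $\xi(C)\in H^2(K_m,\Z_p(2))$.

A matrix $\sm\in M_2(\cO)$ with $\sm\equiv1\pmod N$ is an \'etale isogeny of $A$, acting on column vectors, and $\sm^{-1}\mathcal N=\mathcal N$. It acts by pushforward on $\cH$ and $\mathcal R$, compatibly with $\partial$, and
\begin{equation}\label{eq:proj}
(\sm_*\xi)(C)=\xi(\sm^{-1}C).
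\end{equation}
A superscript $(0)$ denotes the part fixed by $[q]_*$. The group $\mathsf U$ acts on $\cH^{(0)}$ and $\mathcal R^{(0)}$ by $\gamma_*=(q^j\gamma)_*$ for $j\gg0$.

\begin{lem}\label{lem:rigid}
The map $\partial$ is injective on $\cH^{(0)}$.
\end{lem}

\begin{proof}
By purity, deleting finitely many points from $A$ does not change $H^2$. Delete the singular points of $Z$, leaving a smooth curve $Z^\circ$. We have $H^0(Z^\circ,\Z_p(1))=0$, and $H^1(Z^\circ,\Z_p(1))$ injects into $\mathcal R$. So the Gysin sequence gives $\ker\partial=H^2(A,\Z_p(2))$. By Hochschild--Serre, this group is filtered by subquotients of $H^{2-j}(K_m,H^j(A_{\overline\Q},\Z_p(2)))$ for $0\leq j\leq2$. On these, $[q]_*-1$ acts by the unit $q^{4-j}-1$.
\end{proof}

For $g_1,g_2\in\cT$, let $\Theta\in\cH$ be the class of $\{g_1(z_1),g_2(z_2)\}$. By \eqref{eq:norm} it is fixed by all diagonal matrices congruent to $1$ modulo $N$. In particular $\Theta\in\cH^{(0)}$.

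\begin{prop}\label{prop:relation}
Let $\lambda\in1+N'\cO$ and $a\in N'\cO$ be coprime, and put $\sm_a=\left(\begin{smallmatrix}\lambda&0\\-a&1\end{smallmatrix}\right)$. Then there are finitely many $\gamma_i\in\mathsf U$ such that
\[
(\sm_a)_*\Theta=\sum_i\pm(\gamma_i)_*\Theta .
\]
\end{prop}

\begin{proof}
Up to an overall sign, $\partial\Theta=\rho-\rho'$, where
\[
\rho=\sum_R\ord_R(g_2)\cdot g_1|_{E\times R},\qquad\rho'=\sum_R\ord_R(g_1)\cdot g_2|_{R\times E},
\]
and $R$ runs over the closed points of $E[N]$. An upper triangular matrix congruent to $1$ modulo $N$, with upper left entry $\beta$, acts on $E\times R$ as $[\beta]\times1$. So it fixes $\rho$, by \eqref{eq:norm}. Likewise the lower triangular ones fix $\rho'$.

Let $I\subset\mathcal R^{(0)}$ be the $\Z[\mathsf U]$-span of $\rho-\rho'$. The common class of $\rho$ and $\rho'$ modulo $I$ is fixed by the generators of $\mathsf U$. Hence $\gamma_*\rho-\rho'\in I$ for all $\gamma\in\mathsf U$.

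As $\lambda$ is prime to $aN'$, there is $\gamma\in\SL_2(\cO)$ congruent to $1$ modulo $N'$ with the same first column as $\sm_a$. Then $\gamma\in\mathsf U$, the matrix $\gamma^{-1}\sm_a$ is upper triangular, and $\sm_a$ is lower triangular. Therefore
\[
(\sm_a)_*(\rho-\rho')=\gamma_*\rho-\rho'\in I,
\]
and we conclude by Lemma \ref{lem:rigid}.
\end{proof}

\subsection{Specialization at torsion sections}

An \emph{auxiliary prime of level $n$} is an element $\lambda\in1+N'q^n\cO$ whose norm $\ell$ is a rational prime. It splits completely in $K_n$, and $p\mid\ell-1$. The extension $K_n(E[\lambda])/K_n$ has group $(\cO/\lambda)^\times$. It is totally ramified above $\lambda$ and unramified outside $p\lambda$.

\begin{prop}\label{prop:remove}
Let $x\colon K_2(R_{K_m})/p\to\F_p$ be a linear map whose pullback to $M$ kills $M^0$. Let $\lambda$ be an auxiliary prime of level $n\geq m$. Then
\[
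x\bigl(\tr_{K_n(E[\lambda])/K_m}\{g_1(P+t),g_2(Q+t')\}\bigr)=0
\]
for all $g_1,g_2\in\cT$, all generators $P,Q$ of $E[q^n]$, and all nonzero $t,t'\in E[\lambda]$.
\end{prop}

\begin{proof}
Using \eqref{eq:tate}, extend $x$ to a homomorphism $H^2(K_m,\Z_p(2))\to\Q/\Z$. Call a subset $S\subset V^2$ \emph{admissible} if it is compact, open and stable under the diagonal action of $\Gamma_{K_m}$. For $r\gg0$ it gives a finite Galois-stable set $C_r(S)=q^{-r}S/T^2\subset A[p^\infty]$. For $\xi\in\cH^{(0)}$ put
\[
\nu_\xi(S)=x\bigl(\xi(C_r(S))\bigr).
\]
This is additive in $S$. By \eqref{eq:proj} it is independent of $r$, and $\nu_{\gamma_*\xi}(S)=\nu_\xi(\gamma^{-1}S)$ for $\gamma\in\mathsf U$. We say that $\nu_\xi$ vanishes on an open set if it vanishes on all admissible subsets of it.

First, $\nu_\Theta$ vanishes on $V^\times\times V^\times$. Indeed, an admissible subset of $V^\times\times V^\times$ is a disjoint union of sets $\Gamma_{K_m}\cdot(\Gamma_Lv\times\Gamma_Lw)$, for a large layer $L$. On such a set, the projection formula gives the value
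\[
x\bigl(\tr_{L/K_m}\{\eps(g_1,v)_L,\eps(g_2,w)_L\}\bigr)=0 .
\]

Now choose $a\in N'\cO$ with $t'=at$, so that $\ker\sm_a$ is generated by $(t,t')$. Since $\sm_a$ is an automorphism of $T^2$, formula \eqref{eq:proj} gives
\[
\nu(S):=x\bigl(\Theta(C_r(S)+\ker\sm_a)\bigr)=\nu_{(\sm_a)_*\Theta}(\sm_aS).
\]
By Proposition \ref{prop:relation}, $\nu$ vanishes on $\mathcal U=\bigcap_i\sm_a^{-1}\gamma_i(V^\times\times V^\times)$. The complement of $\mathcal U$ is a finite union of sets
\begin{equation}\label{eq:hyper}
\{(v,w):\text{the $\fq$-component of }\alpha v+\alpha'w\text{ is }0\},
\end{equation}
with $\fq\mid p$ a prime of $F$ and $(\alpha,\alpha')\in F^2$ nonzero.

Let $q'>1$ be a power of $q$ with $q'\equiv1\pmod\lambda$, and put $\mathsf d=\mathrm{diag}(q',1)$. This matrix fixes $\Theta$, and fixes $\ker\sm_a$ pointwise. So $\nu(\mathsf dS)=\nu(S)$, and $\nu$ vanishes on every $\mathsf d^{-j}\mathcal U$. If $v,w\in V^\times$, each set \eqref{eq:hyper} contains at most one of the points $(q'^jv,w)$. Thus the $\Gamma$-stable open sets $\mathsf d^{-j}\mathcal U$ cover $V^\times\times V^\times$. By compactness and additivity, $\nu$ vanishes on $V^\times\times V^\times$.

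Take for $S$ the preimage in $V^2$ of the Galois orbit of $(P,Q)$. It lies in $V^\times\times V^\times$, and we may take $r=0$. The expression in the proposition is then $\nu(S)-\nu_\Theta(S)=0$.
\end{proof}

\subsection{Derivatives of symbols}

Let $\lambda$ be an auxiliary prime of level $n$, with norm $\ell$. Put $L=K_n$, $L'=L(E[\lambda])$ and $d=\ell-1$. For a prime $\fL\mid\lambda$ of $L$, let $\fL'$ be the prime of $L'$ above it, with uniformizer $\varpi$. The map $\sigma\mapsto\sigma\varpi/\varpi\bmod\fL'$ is an isomorphism $\Gal(L'/L)\cong\F_\ell^\times$. It is independent of $\fL$, since $L'/F$ is abelian.

Choose a generator $\omega$ of $\F_\ell^\times$, and let $\sigma$ correspond to it. For a unit $e$ of $L$, let $\log_\fL e\in\F_p$ be the discrete logarithm of $e\bmod\fL$ to the base $\omega$, reduced modulo $p$. Define $\zeta_\fL\in\mu_p$ by $\zeta_\fL\equiv\omega^{d/p}\pmod\fL$. With $g_1,g_2,P,Q,t$ as above, put
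\[
u=g_1(P+t),\qquad u'=g_2(Q+t).
\]

\begin{lem}\label{lem:derivative}
For all but finitely many $\lambda$,
\begin{align}
\sum_{\fL\mid\lambda}\log_\fL g_2(Q)\cdot[\fL]&=0\quad\text{in }\Pic(R_L)/p,\label{eq:thaine}\\
\sum_{i=0}^{d-1}i\,\tr_{L'/L}\{u,\sigma^iu'\}&=\pm\,\iota\Bigl(\sum_{\fL\mid\lambda}\log_\fL g_1(P)\log_\fL g_2(Q)\cdot[\fL]\otimes\zeta_\fL\Bigr),\label{eq:derivative}
\end{align}
the second identity holding in $K_2(R_L)/p$.
\end{lem}

\begin{proof}
Discard the finitely many $\lambda$ at which a function in $\cT$ has bad reduction. The point $t$ reduces to $0$ modulo $\fL'$, so $u\equiv g_1(P)$ and $u'\equiv g_2(Q)$ modulo $\fL'$. By \eqref{eq:norm}, the norm of $u$ to $L$ is $g_1(\lambda P)/g_1(P)=1$, and likewise for $u'$.

By Hilbert's Theorem 90, write $u'=\sigma b/b$. The divisor of $b$ is Galois-invariant, since $u'$ is a unit. Also $u'\equiv\omega^{\ord_{\fL'}b}\pmod{\fL'}$, so
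\[
\ord_{\fL'}b\equiv\log_\fL g_2(Q)\pmod p .
\]
The norm $\mathrm Nb\in L$ has valuation $\ord_{\fL'}b$ at $\fL$, and valuation divisible by $d$ at each prime outside $p\lambda$. This proves \eqref{eq:thaine}, which is Thaine's relation.

The identity $(\sigma-1)\sum_ii\sigma^i=d-\sum_i\sigma^i$ shows that the left side of \eqref{eq:derivative} equals
\[
\tr\{u,b^d/\mathrm Nb\}=d\tr\{u,b\}-\{\mathrm Nu,\mathrm Nb\}=p\xi,\qquad\xi=\tfrac dp\tr\{u,b\},
\]
in $K_2(L)$. At a prime outside $p\lambda$, the tame symbol of $\tr\{u,b\}$ is a power of $\mathrm Nu=1$, because the divisor of $b$ is invariant. At $\fL\mid\lambda$, the tame symbol of $\xi$ is, up to the usual sign convention,
\[
u^{(d/p)\ord_{\fL'}b}\equiv\zeta_\fL^{\,\log_\fL g_1(P)\log_\fL g_2(Q)} .
\]
Now \eqref{eq:derivative} follows from the description of $\iota$.
\end{proof}

\subsection{Varying the auxiliary prime}

Let $\fH=\Gal(\overline\Q/F(N'p^\infty))$, an open subgroup of $\Gal(\overline\Q/K_\infty)$. The Artin map gives a continuous homomorphism $\fH\to Y$, $h\mapsto[h]$, whose image has finite index. For $h\in\fH$ and $e\in K_\infty^\times$, define $\kappa_h(e)\in\F_p$ by $h(e^{1/p})=\zeta^{\kappa_h(e)}e^{1/p}$. By the norm relations, the elements
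\[
y_{h,n}=\sum_{\tau\in G_n}\kappa_h(\tau^{-1}\eps_n)\,\tau\in\F_p[G_n]
\]
define $y_h\in\Omega(\cG)$. Call $h$ \emph{regular} if $y_h$ lies in no minimal prime of $\Omega(\cG)$. In that case $\Omega(\cG)/(y_h)$ has dimension at most one, so it is a torsion $\Omega$-module.

Write $\cG=\Delta\times\Z_p^2$ with $\Delta$ finite. The next lemma is proved in Appendix \ref{s:app}.

\begin{lem}\label{lem:sinnott}
Let $e\in\Z[\Delta]$ be nonzero modulo $p$. Then for some $n$, the unit $\eps_n^e$ is not a $p$th power in $F(N'p^\infty)$.
\end{lem}

\begin{cor}\label{cor:dense}
The regular elements are dense in $\fH$.
\end{cor}

\begin{proof}
A minimal prime $\mathfrak P$ of $\Omega(\cG)$ is generated by a maximal ideal of the Artinian ring $\F_p[\Delta]$. So it is killed by some nonzero $e\in\F_p[\Delta]$. The coefficient of $1$ in $ey_{h,n}$ is $\kappa_h(\eps_n^e)$. By Lemma \ref{lem:sinnott}, the homomorphism $\fH\to\Omega(\cG)/\mathfrak P$ given by $h\mapsto y_h$ is therefore nonzero.

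Conjugating $h$ by a lift of $\gamma\in\Gamma$ multiplies $y_h$ by $\gamma^{-1}$. As $\Gamma$ injects into the domain $\Omega(\cG)/\mathfrak P$, the image of $\fH$ is infinite. So the kernel is closed and nowhere dense. There are only finitely many $\mathfrak P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Given $h\in\fH$ and $n$, take a finite Galois extension of $F$ containing $F(N'q^n)$, the Hilbert class field of $K_n$, and the $p$th roots of the conjugates of $\eps_n$. By Chebotarev's theorem, $h$ is the Frobenius of infinitely many primes of this field which have degree one in $F$. Each lies above an auxiliary prime $\lambda$ of level $n$, and we pick one for which Lemma \ref{lem:derivative} holds. Let $\fL$ be the prime of $K_n$ below it, and choose $\omega$ so that $\zeta_\fL=\zeta$. Then for $\tau,\tau_1\in G_n$,
\begin{equation}\label{eq:cheb}
[\tau\fL]=\tau[h],\qquad\zeta_{\tau\fL}=\tau\zeta,\qquad\log_{\tau\fL}(\tau_1\eps_n)=\kappa_h(\tau^{-1}\tau_1\eps_n).
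\end{equation}
The last quantity is the coefficient of $\tau$ in $\tau_1y_{h,n}$.

Applying \eqref{eq:thaine} to $\eps_n$ for every $n$ gives $y_h[h]=0$ in $Y$. So $[h]$ is $\Omega$-torsion for regular $h$. The torsion submodule of $Y$ is closed, so by Corollary \ref{cor:dense} it contains the image of $\fH$. Hence $Y$ and $M$ are torsion.

Next let $x$ be a continuous functional on $M$ which kills $M^0$. It comes from $K_2(R_{K_m})/p$ for some $m$. Let $h$ be regular, and define a function on $G_m$ by
\[
\chi(\tau)=x\bigl(\iota(\tau[h]\otimes\tau\zeta)\bigr).
\]
For $n\geq m$, let $B_n$ be the diagonal bilinear form on $\F_p[G_n]$ with $B_n(\tau,\tau)=\chi(\tau|_{K_m})$. By \eqref{eq:conj}, any two conjugates $\tau_1\eps_n$ and $\tau_2\eps_n$ have the form $g_1(P)$ and $g_2(Q)$. Apply $x\circ\tr_{K_n/K_m}$ to \eqref{eq:derivative}. The left side gives zero by Proposition \ref{prop:remove}, so \eqref{eq:cheb} yields
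\[
B_n(\tau_1y_{h,n},\tau_2y_{h,n})=0 .
\]
Thus the ideal $(y_{h,n})$ is totally isotropic, and the rank of $B_n$ is at most twice its codimension.

That codimension is the dimension of the $\Gamma_{K_n}$-coinvariants of a finitely generated torsion module over $\Omega\cong\F_p[[X_1,X_2]]$. It is therefore $O(q^n)$. But if $\chi\neq0$, the rank of $B_n$ is at least $[K_n:K_m]=q^{2(n-m)}$. Hence $\chi=0$.

By density, $x$ kills $\iota([h]\otimes\zeta)$ for every $h\in\fH$. Since $x$ was arbitrary, $M^0$ contains these elements, and they form a subgroup of finite index in $M$.
\end{proof}

\section{The cup product pairings and applications}\label{s:greenberg}

\subsection{Pairings of large rank}

For a layer $L$, let $\mathcal A_L\subset H^1(R_L,\F_p)$ be the span of the $\eps_L$ with $\eps\in\cC$. Restriction maps $\mathcal A_L$ into $\mathcal A_{L'}$ for $L\subset L'$. Since $K_\infty$ contains $\mu_{p^\infty}$, a norm-compatible system of units can be twisted into $\varprojlim H^1(R_L,\Z_p)$. So the elements of $\mathcal A_L$ lift to $H^1(R_L,\Z_p)$, that is,
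\begin{equation}\label{eq:lift}
\mathcal A_L\subset\Hom(\Gal(\widetilde L/L),\F_p).
\end{equation}
For $\eps,\eps'\in\cC$, the norm relations also give an $M^0$-valued measure on $\Gamma$,
\[
\Xi(\eps,\eps')=\Bigl(\sum_{\sigma\in\Gal(L/K)}(\sigma\eps_L\smile\eps')\,[\sigma]\Bigr)_L .
\]

\begin{lem}\label{lem:line}
There is a basis $\gamma,\gamma'$ of $\Gamma$ with the following properties. Let $\Gamma'=\gamma'^{\,\Z_p}$, and let $K'_\infty$ be its fixed field. Then $M/(\gamma'-1)M$ is finite, and $M^0$ is generated over $\Omega$ by the $\eps_L\smile\eps'$ with $\eps,\eps'\in\cC$ and $L\subset K'_\infty$.
\end{lem}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $\Omega$. For each of the finitely many nonzero functionals $y$ on $M^0/\mathfrak nM^0$, choose $\eps,\eps'$ such that $y(\Xi(\eps,\eps'))\in\Omega$ is nonzero. Choose also a nonzero element of $\Omega$ which kills $M$.

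Distinct rank one direct summands $\Gamma'$ of $\Gamma$ give distinct prime ideals $(\gamma'-1)$. So we can choose $\gamma'$ such that $\gamma'-1$ divides none of these finitely many elements. Then $M/(\gamma'-1)M$ is finite. Also, no nonzero $y$ kills all the $\eps_L\smile\eps'$ with $L\subset K'_\infty$, so these generate $M^0$ by Nakayama's lemma.
\end{proof}

Put $\Omega'=\Omega(\Gamma')$, and let $\bk$ be an algebraic closure of its fraction field. The module $M$ is finitely generated over $\Omega'$, so
\[
W=\Hom_{\Omega'}(M,\bk)
\]
has finite dimension $r_0$ over $\bk$. For $x\in W$ and a layer $L\subset K'_\infty$, let $r_L(x)$ be the rank over $\bk$ of the matrix
\[
\bigl(x(a\smile u)\bigr)_{a\in\mathcal A_L,\ u\in U}.
\]
It is nondecreasing in $L$.

\begin{prop}\label{prop:rank}
There is a layer $K'\subset K'_\infty$ such that $r_{K'}(x)>r_0$ for every nonzero $x\in W$.
\end{prop}

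\begin{proof}
The $x$ for which $r_L(x)$ is bounded in $L$ form a $\Gamma$-stable subspace of $W$. Suppose that it is nonzero. Then it contains an eigenvector $x$ for $\gamma$, say $x\circ\gamma=\beta x$ with $\beta\in\bk^\times$.

The kernel of $x$ is an $\Omega$-submodule. It does not contain $M^0$, since $M/M^0$ is finite and $\bk$ is torsion-free over $\Omega'$. By Lemma \ref{lem:line}, there are $\eps,\eps'$ such that $x(\Xi(\eps,\eps'))$ pushes forward to a nonzero measure $\mu$ on $\Gamma/\Gamma'$. After scaling $x$, we may assume that it takes values in the valuation ring $\mathfrak o$ of a finite extension of $\mathrm{Frac}\,\Omega'$. Thus $\mu$ lies in the domain $\mathfrak o[[\Gamma/\Gamma']]$.

Replacing $\eps'$ by $\gamma^i\eps'$ replaces $\mu$ by $\beta^i[\gamma]^i\mu$. These measures, for $i\geq0$, are linearly independent over $\mathrm{Frac}\,\mathfrak o$, hence over $\bk$. Any finite number of them are already independent at some finite level $L$. This contradicts the boundedness of $r_L(x)$.

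So the Zariski closed subsets $\{x:r_L(x)\leq r_0\}$ of the projective space of $W$ decrease with $L$ and have empty intersection. One of them is therefore empty.
\end{proof}

\subsection{Tangent cones}

For a number field $L\supset K$, write $\widetilde\Gamma_L=\Gal(\widetilde L/L)\cong\Z_p^{d_L}$. Let $\widetilde M_L$ be the inverse limit of $H^2(R_{L'},\F_p)$ over the finite extensions $L'$ of $L$ in $\widetilde L$.

\begin{prop}\label{prop:cone}
The support of $\widetilde M_{K'}$ over $\Omega(\widetilde\Gamma_{K'})$ has codimension at least two.
\end{prop}

\begin{proof}
Put $d=d_{K'}$, $\widetilde\Omega=\Omega(\widetilde\Gamma_{K'})$ and $\Omega_1=\Omega(\Gamma_{K'})$, a quotient of $\widetilde\Omega$. The ring $R_{K'}$ has $p$-cohomological dimension at most two. So by \cite[Proposition 1.6.5]{FK} there is a complex of finite free $\widetilde\Omega$-modules
\[
C^0\to C^1\xrightarrow{\ D\ }C^2
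\]
whose tensor product with a finitely generated $\widetilde\Omega$-module computes, functorially, the cohomology of $R_{K'}$ with coefficients in that module. By Shapiro's lemma, $D$ has cokernel $\widetilde M_{K'}$, and $C^\bullet\otimes\Omega_1$ has cohomology $U$ and $M$ in degrees one and two.

Choose a basis $\gamma_1,\dots,\gamma_d$ of $\widetilde\Gamma_{K'}$, with dual basis $a_1,\dots,a_d$ of $\Hom(\widetilde\Gamma_{K'},\F_p)$. Let $\partial_i\colon\widetilde\Omega\to\Omega_1$ be the continuous derivation which sends a group element $\tau$ to $a_i(\tau)\tau$. It makes the dual numbers over $\Omega_1$ into an $\widetilde\Omega$-module, which is the extension of $\Omega_1$ by itself defined by $\pm a_i$. Computing its connecting map in two ways, we get
\begin{equation}\label{eq:bock}
a_i\smile[u]=\pm[(\partial_iD)u]\qquad\text{for cocycles }u\in C^1\otimes\Omega_1,
\end{equation}
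with a sign independent of $i$ and $u$.

Suppose the proposition is false. Then some prime element $\mathsf f\in\widetilde\Omega$ divides all minors of $D$ of size $\operatorname{rank}C^2$. Its image in $\Omega_1$ is not a unit, so lies in a prime $\mathfrak P$ of height one. This prime belongs to the support of $M$. As $M/(\gamma'-1)M$ is finite, $\gamma'-1\notin\mathfrak P$. Hence $\mathfrak o=\Omega_1/\mathfrak P$ is a finite extension of $\Omega'$, and we embed it in $\bk$ over $\Omega'$.

Let $z\colon\widetilde\Omega\to\Omega_1\to\mathfrak o\subset\bk$ be the resulting map. The cokernel of the matrix $z(D)$ over $\bk$ is $\mathcal V=M\otimes_{\Omega_1}\bk$. Its dual $\mathcal V^\vee$ is a nonzero subspace of $W$. Put $r=\dim\mathcal V$, so $1\leq r\leq r_0$.

We expand around $z$ by means of the homomorphism
\[
\Phi\colon\widetilde\Omega\to\mathfrak o[[T_1,\dots,T_d]],\qquad\gamma_i\mapsto z(\gamma_i)(1+T_i).
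\]
It is an extension of scalars followed by an invertible change of variables, so it is injective. Thus $\Phi(\mathsf f)$ is nonzero with constant term zero, and its lowest homogeneous part $\mathsf f_0$ has positive degree. We have
\[
\Phi(D)=z(D)+\sum_iT_i\,z(\partial_iD)+(\text{higher terms}).
\]
Row and column operations over $\bk[[T_1,\dots,T_d]]$ split $\Phi(D)$ into an identity block and a block $D'$ with $r$ rows and no constant term. The linear part of $D'$ is the induced map
\[
D_1(T)=\sum_iT_i\,z(\partial_iD)\colon\ker z(D)\to\mathcal V .
\]
The $r\times r$ minors of $D'$ are divisible by $\Phi(\mathsf f)$. Comparing terms of degree $r$, those of $D_1(T)$ are divisible by $\mathsf f_0$.

Consider the variety of pairs $(t,[x])$ with $t\in\bk^d$, $[x]$ a line in $\mathcal V^\vee$, and $x\circ D_1(t)=0$. Its projection to $\bk^d$ contains the hypersurface $\mathsf f_0=0$, so it has dimension at least $d-1$. On the other hand, by \eqref{eq:bock} every such pair satisfies
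\[
\sum_it_i\,x(a_i\smile u)=0\qquad\text{for all }u\in U .
\]
By \eqref{eq:lift} and Proposition \ref{prop:rank}, for each $[x]$ these are at least $r_0+1$ independent linear conditions on $t$. So the variety has dimension at most $(r-1)+d-(r_0+1)\leq d-2$, a contradiction.
\end{proof}

\subsection{Greenberg's conjecture}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $n_0$ with $K'\subset K_0F(p^{n_0})$. Since $K_\infty/K'$ is a pro-$p$ extension unramified outside $p$, it suffices to treat any finite extension $L$ of $K'$ inside the maximal such extension of $K'$. Let $G$ be the Galois group of that maximal extension, and $G_L\subset G$ the subgroup fixing $L$. Below, the dimension of a module is the Krull dimension of its support.

As $G$ is pro-$p$, the module $\F_p[G/G_L]$ is a successive extension of trivial modules. By Shapiro's lemma and Proposition \ref{prop:cone}, $H^2(R_L,\widetilde\Omega)$ has dimension at most $d_{K'}-2$. The group $\Gamma_1=\Gal(L\widetilde K'/L)$ is open in $\widetilde\Gamma_{K'}$, so $\widetilde\Omega$ is finite and free over $\Omega(\Gamma_1)$. Hence $H^2(R_L,\Omega(\Gamma_1))$ also has dimension at most $d_{K'}-2$. By right exactness of $H^2$, it is the quotient of $\widetilde M_L$ by an ideal with $d_L-d_{K'}$ generators. Therefore $\widetilde M_L$ has dimension at most $d_L-2$.

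Let $\Lambda=\Z_p[[\widetilde\Gamma_L]]$, a ring of dimension $d_L+1$. The finitely generated $\Lambda$-module $\varprojlim_{L'\subset\widetilde L}H^2(R_{L'},\Z_p(1))$ reduces modulo $p$ to $\widetilde M_L$. So it has dimension at most $d_L-1$, and is pseudo-null. By Kummer theory it contains $X'=\varprojlim\Pic(R_{L'})\otimes\Z_p$, which is therefore pseudo-null too.

Finally, the kernel of the surjection $X(\widetilde L)\to X'$ is generated by decomposition groups above $p$. It is thus a quotient of $\bigoplus_{\fq\mid p}\Z_p[[\widetilde\Gamma_L/D_\fq]]$, where $D_\fq\subset\widetilde\Gamma_L$ is the decomposition group of the prime $\fq$ of $L$. Each $D_\fq$ has open image in $\Gamma$, so has rank at least two. Hence this kernel is pseudo-null, and so is $X(\widetilde L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cm}]
Let $F$ be the CM field of $\mathsf E$. The field $\Q(\mathsf E[p^\infty])$ is abelian over $F$ and is a finite extension of $F(p^\infty)$. So it equals $K_0F(p^\infty)$ for some finite abelian $K_0/F$. For large $n$, the field $\Q(\mathsf E[p^n])$ lies between $K_0F(p^{n_0})$ and $K_\infty$, and Theorem \ref{thm:main} applies.
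\end{proof}

\appendix

\section{Non-vanishing of elliptic units modulo $p$}\label{s:app}

We prove Lemma \ref{lem:sinnott}. Write $e=\sum e_\delta\delta$, and suppose that every $\eps_n^e$ is a $p$th power in $F(N'p^\infty)$. Translating $e$, we may assume $p\nmid e_1$.

\subsection*{Step 1: descent to finite level}
Put $L_n=F(N'q^n)$ and $L_\infty=F(N'p^\infty)$. By \eqref{eq:norm}, the $\eps_n$ are also norm-compatible in this tower. The Kummer class of $\eps_{n+1}^e$ over $L_{n+1}$ is a homomorphism $\Gal(L_\infty/L_{n+1})\to\mu_p$. Its corestriction to $L_n$ is its composite with the transfer $\tau\mapsto\tau^{q^2}$. This is trivial, because $\Gal(L_\infty/L_{n+1})=\Gal(L_\infty/L_n)^q$. So $\eps_n^e$ is a $p$th power in $L_n$.

Let $\pi'=\bar\pi$ if $p$ splits in $F$, and $\pi'=1$ otherwise. Then $q\cO=\pi'\mathfrak a$ with $\mathfrak a$ a power of $\fp$. Write $\pi'^{\,n-1}P_n=Q_n+R_n$, where $Q_n$ generates $E[\mathfrak a^n]$ and $R_n$ generates $E[\pi']$. By \eqref{eq:norm}, the norm of $\eps_n$ from $L_n$ to $F(N'\pi'\mathfrak a^n)$ is $g_0(Q_n+R_n)$. Restrict to an infinite set of $n$ on which $R_n=R$ is constant. For these $n$,
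\begin{equation}\label{eq:power}
g_0(Q_n+R)^e\ \text{ is a $p$th power in }F(N'\pi'\mathfrak a^n).
\end{equation}

\subsection*{Step 2: sorting the conjugates}
Let $\Delta_0\subset\Delta$ consist of the elements $\sigma_s$ with $s_\fp=1$. Such an id\`ele $s$ is a unit at every finite place. Indeed, some power $s^k$ with $k\geq1$ acts trivially on $F(p^\infty)$, so lies in $F^\times\prod_{\fq\nmid p}\cO_\fq^\times$. Its component at $\fp$ shows that the factor in $F^\times$ is $1$.

For each $\delta\in\Delta_0$ choose such an id\`ele $s_\delta$, with $s_1=1$. By \eqref{eq:rec}, for $Q\in E[\fp^\infty]$ the contribution of $\Delta_0$ to $g_0(Q+R)^e$ is the value of the rational function
\[
\psi_0(Q)=\prod_{\delta\in\Delta_0}\prod_{\alpha\in J}\theta_E\bigl(s_\delta^{-1}(\alpha P_0+R)+Q\bigr)^{e_\delta}.
\]
The points $s_\delta^{-1}(\alpha P_0+R)$ are distinct. For if those indexed by $(\delta,\alpha)$ and $(\delta',\alpha')$ agree, then $s_\delta/s_{\delta'}$ is $1$ modulo $q$ and lies in $J$ modulo $f$. So $\delta/\delta'\in\Gamma\cap\Delta=1$, and then $\alpha=\alpha'$. These points have order prime to $c$. It follows that $\psi_0$ has order $-e_1$ at $t-P_0-R$, for any nonzero $t\in E[c]$.

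For $\delta\in\Delta-\Delta_0$, formula \eqref{eq:conj} shows that the contribution is $\psi_\delta(u_\delta Q)$. Here $\psi_\delta$ is a power of a translate of $g_\delta$, and $u_\delta\in\cO_\fp^\times$ is the $\fp$-component of $\eta_\delta$. We have $u_\delta\notin F$, since otherwise $\delta$ would lie in $\Delta_0$. Putting $I=\{0\}\sqcup(\Delta-\Delta_0)$ and $u_0=1$, we obtain
\[
g_0(Q+R)^e=\prod_{i\in I}\psi_i(u_iQ)\qquad(Q\in E[\fp^\infty]).
\]

\subsection*{Step 3: reduction modulo $\fp$}
Fix a place of $\overline\Q$ above $\fp$. Let $\breve\cO$ be the ring of integers in the completed maximal unramified extension of $F_\fp$. We use the model of $E$ over $F(N')$, which has good reduction $\bar E$ over $\breve\cO$. Its formal group, with parameter $z$, is a Lubin--Tate formal $\cO_\fp$-module \cite[II.1.10]{dS}.

The divisor of $\psi_i$ is supported on nonzero torsion points with annihilator prime to $\fp$. These points are defined over $\breve\cO$, and they remain distinct and nonzero on reduction. Also $\psi_i(0)$ is a unit of $\breve\cO$. So $\psi_i$ has an expansion in $\breve\cO[[z]]^\times$, and the divisor of its reduction $\bar\psi_i$ is the reduction of its divisor. Let $\phi_i$ be the quotient of $d\log\bar\psi_i$ by a fixed nonzero invariant differential. Since $p\nmid e_1$, the function $\phi_0$ has a pole.

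Put $\Psi(z)=\prod_i\psi_i([u_i]z)$. The parameter $z_n$ of $Q_n$ is a root of an Eisenstein polynomial over $\breve\cO$, of degree $k_n\to\infty$. The field $F(N'\pi'\mathfrak a^n)$ embeds in the fraction field of the valuation ring $\breve\cO[z_n]$. By \eqref{eq:power}, $\Psi(z_n)=h_n(z_n)^p$ for some $h_n\in\breve\cO[z]$. The Eisenstein polynomial then divides $\Psi-h_n^p$, so $\bar\Psi\equiv\bar h_n^p\pmod{z^{k_n}}$. Letting $n$ grow, we find that $\bar\Psi$ has derivative zero. Hence
\begin{equation}\label{eq:dlog}
\sum_{i\in I}\bar u_i\,\phi_i([u_i]z)=0\quad\text{in }\overline\F_p[[z]].
\end{equation}

\subsection*{Step 4: the poles cannot cancel}
Let $B\subset\bar E^I$ be the Zariski closure of the formal curve $j(z)=([u_i]z)_{i\in I}$. It is irreducible. The closure of $(j(z),j(z'))$ is $B\times B$, and $j$ is a homomorphism, so $B+B\subset B$. Thus $B$ is an abelian subvariety. Its projections $\mathrm{pr}_i$ to $\bar E$ are surjective, and \eqref{eq:dlog} says that $\sum\bar u_i\,\phi_i\circ\mathrm{pr}_i=0$ on $B$.

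Let $B_0$ be the reduced identity component of $\ker\mathrm{pr}_0$. The term with $i=0$ has a pole along a translate of $B_0$. So some term with $i\neq0$ has one too, and then $\mathrm{pr}_i$ kills $B_0$. Now $\mathrm{pr}_0$ and $\mathrm{pr}_i$ both induce isogenies $B/B_0\to\bar E$. Therefore $k\,\mathrm{pr}_i=\varphi\circ\mathrm{pr}_0$ for some integer $k\neq0$ and some $\varphi\in\mathrm{End}(\bar E)$.

On the formal group, this says $\varphi=[ku_i]$. Both $\mathrm{End}(\bar E)$ and $\cO_\fp$ act faithfully there, so $\varphi$ commutes with $\cO$. But $F$ is its own centralizer in $\mathrm{End}(\bar E)\otimes\Q$, whether $\bar E$ is ordinary or supersingular. So $u_i\in F$, contradicting Step 2. This proves Lemma \ref{lem:sinnott}.\qed

\end{document}
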